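\documentclass[UKenglish,letterpaper,11pt]{article}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\Ff}{\mathbb{F}_2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\title{Factoring Ordered Relations of Any Arity into Binary ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in a hereditary class of ordered relational structures with at most exponential growth, every relation, whatever its arity, is a bounded union of tree-shaped products of binary relations of bounded twin-width. We also show that these classes are exactly the monadically dependent ones. This extends to all finite signatures the structure theory of ordered graphs and matrices of Bonnet, Giocanti, Ossona de Mendez, Simon, Thomass\'e and Toru\'nczyk [JACM '24].

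It follows that every hereditary class of ordered structures, for instance of ordered uniform hypergraphs, has growth either $2^{O(n)}$ or $n^{\Omega(n)}$. In the first case, first-order model checking is fixed-parameter tractable, and the class is a first-order transduction of a fixed power of the class of separable permutations.
\end{abstract}

\section{Introduction}\label{sec:intro}

When a hereditary class has few members, one expects a reason for it, in the form of a recipe assembling these members from simple pieces. Permutations are the model case. By the Marcus--Tardos theorem~\cite{MT,Klazar}, only $2^{O(n)}$ permutations of size $n$ avoid a given pattern. Guillemot and Marx~\cite{GM} showed that they have bounded \emph{twin-width}, as the parameter is now called~\cite{TW1}, and Bonnet, Bourneuf, Geniet and Thomass\'e~\cite{BBGT} factorised them into boundedly many separable permutations. Ordered graphs and matrices behave similarly: exponential growth, bounded twin-width and monadic dependence are equivalent for them, and they make first-order logic tractable~\cite{TW4}. This theory stops at arity two, since twin-width is a parameter of binary relations. In this paper we extend it to all arities.

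An \emph{ordered structure} is a finite set $X$ with a linear order $<$ and some further relations. All structures of a class share one finite signature. For a class $\Cc$, let $\Cc_n$ be the set of $n$-element induced substructures of its members, up to isomorphism. We call $\Cc$ \emph{exponential} if $|\Cc_n|=2^{O(n)}$. It is \emph{monadically dependent} if one cannot obtain all graphs by colouring its structures and applying a fixed first-order (FO) formula.

Two constructions relate a relation $T\subseteq X^p$, $p\ge 2$, to binary ones. The first sums out all variables but two. Choose distinct positions $i,j$, and a set $\Lambda_l\subseteq X$ for each other position $l$. Let $H(x,y)$ be the parity of the number of tuples $\bar x\in T$ with $x_i=x$, $x_j=y$, and $x_l\in\Lambda_l$ for $l\neq i,j$. We call the binary relation $H$ a \emph{Hessian} of $T$, since it is a block of second derivatives of the multilinear form that $T$ defines over $\Ff$.

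The second goes the other way. Take a tree with leaves $1,\dots,p$ whose other nodes have degree three, orient its edges, and label each edge with a binary relation on $X$. The \emph{tree product} of these relations is the set of assignments of elements of $X$ to the leaves that can be extended to all nodes so that the relation of every edge holds. For $p=3$, this is a relation of the form
\[ \exists u\quad A(u,x)\wedge B(u,y)\wedge C(u,z). \]

Our main result is the following.

\begin{theorem}\label{thm:main}
For any class $\Cc$ of ordered structures, of any arity, the following are equivalent.
\begin{enumerate}
\item\label{it:exp} $\Cc$ is exponential.
\item\label{it:dep} $\Cc$ is monadically dependent.
\item\label{it:hess} The structures $(X,<,H)$, where $H$ is a Hessian of a relation of a structure of $\Cc$, have bounded twin-width.
\item\label{it:fact} For some $k$, every relation of arity at least two in a structure of $\Cc$ is a union of at most $k$ tree products of binary relations $E$ such that $(X,<,E)$ has twin-width at most $k$.
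\end{enumerate}
\end{theorem}

Condition~\ref{it:hess} provides a twin-width for ordered structures of any arity, namely the largest twin-width of a Hessian. Condition~\ref{it:fact} says that the only way to obtain an exponential class is to combine binary ones. The factorisation can be computed in polynomial time.

\subsection{The gap in growth}

Balogh, Bollob\'as and Morris~\cite{BBM} conjectured that the growth of hereditary classes of ordered graphs jumps from exponential to factorial, and this was proved in~\cite{TW4}. In higher arity, such a jump was known for classes of ordered hypergraphs closed under deleting and shrinking edges~\cite{BBM,KM}, where the exponential classes are sparse. For general hereditary classes, Braunfeld and Laskowski proved one half of it.

\begin{theorem}[\cite{BL}]\label{thm:BL}
If a hereditary class $\Cc$ of relational structures is not monadically dependent, then there is $\varepsilon>0$ such that $|\Cc_n|\ge n^{\varepsilon n}$ for all large $n$.
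\end{theorem}

The other half is the implication from~\ref{it:dep} to~\ref{it:exp} in Theorem~\ref{thm:main}. It needs the order, as subcubic graphs are monadically dependent and have superexponential growth. Together, the two halves give a Stanley--Wilf theorem for all ordered structures.

\begin{theorem}\label{thm:gap}
Every hereditary class $\Cc$ of ordered structures satisfies $|\Cc_n|=2^{O(n)}$ or $|\Cc_n|=n^{\Omega(n)}$.
\end{theorem}

In particular, this holds for every class of ordered $p$-uniform hypergraphs closed under induced subhypergraphs.

\subsection{Applications to algorithms and to permutations}

FO model checking asks whether a given structure satisfies a given sentence. A central conjecture of algorithmic model theory states that it is fixed-parameter tractable on every monadically dependent class. For ordered binary structures, this is a theorem of~\cite{TW4}. Beyond arity two, monadic dependence has been described under sparsity assumptions: for monotone classes by Braunfeld, Dawar, Eleftheriadis and Papadopoulos~\cite{BDEP}, and for tree-ordered weakly sparse classes by Buffi\`ere, Lin, Ne\v{s}et\v{r}il, Ossona de Mendez and Siebertz~\cite{BLNOS}. We prove the conjecture for all ordered structures.

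\begin{theorem}\label{thm:mc}
Let $\Cc$ be a monadically dependent class of ordered structures of arity at most $p$. One can decide whether an $n$-element structure of $\Cc$ satisfies an FO sentence $\phi$ in time $f(|\phi|)\cdot n+O(n^{cp})$. Here $c$ is an absolute constant, while $f$ and the hidden factor depend only on $\Cc$.
\end{theorem}

In~\cite{BBGT}, the factorisation of permutations is used to derive all \emph{binary} structures of bounded twin-width from one class of permutations. This now extends to every signature. Let $\Sep^\kappa$ be the class of products of $\kappa$ separable permutations.

\begin{theorem}\label{thm:sep}
There is an absolute constant $\kappa$ with the following property. A class of relational structures, of any arity, is an FO transduction of $\Sep^\kappa$ if and only if its members can be linearly ordered so as to form an exponential class.
\end{theorem}

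\subsection{Overview of the proof of Theorem~\ref{thm:main}}

We use the binary case~\cite{TW4} as a black box, and perform two inductions on the arity. The first only counts. The second builds the factorisation, and relies on the first.

\paragraph*{Naming tuples by elements.}
Let $T$ be a $p$-ary relation from a monadically dependent class. We first show that the elements have only $O(|A|)$ types over any set $A$. Sort the types lexicographically, and look at the first tuple on which each type differs from the next. These tuples distinguish all the types, and each of them is definable from a single element. The question thus becomes one about two definable graphs, for which linear bounds are known.

\paragraph*{Removing twins.}
By sampling, a quarter of the elements have a twin, up to boundedly many exceptional elements. When we delete such an element $x$, we only need to remember the tuples containing both $x$ and one of its exceptions. Since the exceptions are definable from $x$, these tuples form relations of arity $p-1$. By induction they cost $O(n)$ bits, and so the class is exponential.

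This brings closure properties which are not apparent from monadic dependence. Exponential classes can be superposed on a common order, and they are stable under parity quantifiers. In particular their Hessians have bounded twin-width.

\paragraph*{Linked intervals.}
Call two intervals \emph{linked} if some Hessian has large rank between them. A variant of the Marcus--Tardos theorem lets us merge consecutive intervals, from singletons up to $X$, so that each interval is linked to few others. Although links are binary, they control the whole of $T$: the elements of an interval have boundedly many types over the union of the other intervals not linked to it. The reason is that a multilinear map over $\Ff$ with small rank in each argument takes few values.

\paragraph*{The first two entries to meet.}
Follow a tuple along these merges, and stop just before two of its entries fall in equal or linked intervals. At this point, both entries can be replaced by any elements of the same types. So they can be replaced by a single variable naming the current merge, together with a bounded amount of information. This lowers the arity by one, and creates one internal node of the tree product.

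\subsection{Perspectives}

The exponent in Theorem~\ref{thm:gap} comes from Theorem~\ref{thm:BL}, and may depend on the class. Consider $n/p$ disjoint $p$-tuples, with each coordinate ranging over its own interval, such that the first $p-1$ coordinates increase together and the last is permuted arbitrarily. These structures generate a class of growth $n^{n/p+o(n)}$.

\begin{question}
Does every hereditary class of ordered structures of arity at most $p$ which is not exponential have growth at least $n^{n/p-o(n)}$?
\end{question}

For ordered graphs, the answer is positive, and the minimal non-exponential classes are known~\cite{TW4}. This list is also used there to prove that model checking is hard on all non-exponential hereditary classes. We give neither such a list nor a hardness result in higher arity.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} states the results on binary structures that we use, and proves the closure properties of exponential classes. Section~\ref{sec:count} shows that monadically dependent classes are exponential, which yields Theorem~\ref{thm:gap}. Section~\ref{sec:hess} studies Hessians and constructs the sequence of merges. Section~\ref{sec:arity} reduces the arity and completes the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:mc} and~\ref{thm:sep} are proved in Sections~\ref{sec:algo} and~\ref{sec:sep}.

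\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and identify a linear order on $n$ elements with $[n]$. Relations are identified with their indicator functions. All ranks are over $\Ff$.

\subsection{First-order transductions}

An \emph{interpretation} produces a new structure from a given one. It consists of one FO formula selecting a subset of the domain, and one FO formula for each new relation. A \emph{transduction} first adds a fixed number of arbitrary unary relations, called \emph{colours}, and then applies an interpretation. A class $\Dc$ is a \emph{transduction of} $\Cc$ if a single transduction produces every member of $\Dc$ from some member of $\Cc$. The class $\Cc$ is \emph{monadically dependent} if the class of all graphs is not a transduction of $\Cc$.

Transductions compose, so a transduction of a monadically dependent class is monadically dependent. This applies in particular to forgetting relations and to taking induced substructures.

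\subsection{Twin-width}

In a binary structure, two disjoint sets $Q,Q'$ are \emph{homogeneous} if every binary relation is constant on $Q\times Q'$ and on $Q'\times Q$. A \emph{partition sequence} starts from the partition into singletons, and merges two parts at a time until one is left. It has \emph{width} at most $d$ if, at all times, each part is homogeneous to all but at most $d$ other parts. The \emph{twin-width} is the least width of a partition sequence~\cite{TW1}. In an ordered structure, the order counts as one of the relations.

A \emph{rank-$k$ grid} in a matrix consists of $k$ disjoint intervals of rows and $k$ disjoint intervals of columns, such that the $k^2$ submatrices they define all have rank at least $k$.

\begin{theorem}[\cite{TW4}]\label{thm:binary}
A class of ordered binary structures has bounded twin-width if and only if it is exponential, if and only if it is monadically dependent. In that case, there is $k$ such that the matrices of its relations have no rank-$k$ grid, and partition sequences of bounded width can be computed in polynomial time, with an absolute exponent.
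\end{theorem}

\begin{theorem}[\cite{kernels,Przy}]\label{thm:nbhd}
For every $d$ there is $c$ such that, in a graph of twin-width at most $d$, the vertices have at most $c|A|$ distinct neighbourhoods in any non-empty set $A$ of vertices.
\end{theorem}

\subsection{Operations on exponential classes}

The \emph{superposition} of two classes of ordered structures consists of all structures obtained by placing a member of each on the same ordered set. The \emph{parity quantifier} $\bigoplus y\,\phi$ states that the number of elements $y$ satisfying $\phi$ is odd. For binary relations, the next lemma follows from~\cite{TW4,TW5}. The way its proof bounds the number of slices is borrowed from~\cite{BDSZ}.

\begin{lemma}\label{lem:closure}
The superposition of two exponential classes is exponential. If $\Cc$ is exponential and $\phi(\bar x)$ is an FO formula, possibly with parity quantifiers, then the structures $(X,<,\phi(S))$ for $S\in\Cc$ form an exponential class, where $\phi(S)$ is the relation defined by $\phi$ in $S$.
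\end{lemma}

\begin{proof}
Under superposition, the numbers of substructures of size $n$ are at most multiplied. We prove the second statement by induction on $\phi$. A definition without quantifiers commutes with taking substructures. With the first statement, this settles atomic formulas, connectives and dummy variables. It remains to apply $\exists y$ or $\bigoplus y$ to a relation $T(\bar z,y)$, where the structures $(X,<,T)$ have at most $c^n$ substructures of each size $n$, with $c\ge1$.

Fix $A\subseteq X$ of size $n$. The \emph{slice} of $y\in X$ is the set of tuples $\bar z$ over $A$ such that $T(\bar z,y)$ holds. Let $Y\subseteq X\setminus A$ consist of $m\ge n$ elements with distinct slices. An $n$-element subset $Y'$ of $Y$ is determined by the isomorphism type of the substructure on $A\cup Y'$ with $A$ marked. Hence
\[ (m/n)^n\le\binom mn\le (2c)^{2n}, \]
and $m\le4c^2n$. Counting the elements of $A$, there are at most $(4c^2+1)n$ slices.

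Choose a set $B$ with one representative of each slice in the case of $\exists y$, and one representative of each slice shared by an odd number of elements in the case of $\bigoplus y$. Restricting the quantifier to $B$ does not change the resulting relation on $A$. This relation is therefore determined by the substructure on $A\cup B$ with $A$ and $B$ marked. As $|A\cup B|=O(n)$, there are $2^{O(n)}$ possibilities.
\end{proof}

\begin{corollary}\label{cor:easy}
An exponential class is monadically dependent, and its Hessians have bounded twin-width.
\end{corollary}

\begin{proof}
Adding a colour is a superposition with an exponential class. So by Lemma~\ref{lem:closure}, a transduction produces only $2^{O(n)}$ non-isomorphic graphs on $n$ vertices, hence not all graphs. A Hessian of a $p$-ary relation is defined with $p-2$ colours and $p-2$ parity quantifiers. The Hessians thus form an exponential class, and Theorem~\ref{thm:binary} applies.
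\end{proof}

\section{Counting monadically dependent structures}\label{sec:count}

In this section we prove that monadically dependent classes are exponential. Consider a structure $(X,<,T)$ where $T$ has arity $p\ge2$. For $x\in X$, $\bar z\in X^{p-1}$ and $i\in[p]$, let $T_i(x;\bar z)$ be the value of $T$ on the tuple obtained by inserting $x$ at position $i$ in $\bar z$. Let also $T_0(x;\bar z)$ be the truth value of $x<z_1$. The \emph{type of $x$ over} $A\subseteq X$ is the function
\[ (i,\bar z)\longmapsto T_i(x;\bar z),\qquad 0\le i\le p,\quad \bar z\in A^{p-1}. \]

\subsection{Few types}

\begin{lemma}\label{lem:types}
For any monadically dependent class of structures $(X,<,T)$, there is an integer $c$ such that in each of them, the elements have at most $c|A|$ types over any non-empty set $A$.
\end{lemma}

\begin{proof}
Let $Y\subseteq X\setminus A$ be a set of at least two elements with distinct types over $A$. It suffices to show that $|Y|=O(|A|)$.

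Order the indices $(i,\bar z)$ lexicographically, so that types become binary words, and sort $Y$ by the lexicographic order of these words. For each $y\in Y$ except the last, let $\delta(y)$ be the first index at which the words of $y$ and of its successor differ. Let $\Delta$ be the set of all the $\delta(y)$. In a sorted list of words, the first difference between any two words is also the first difference between some two consecutive words. So any two elements of $Y$ differ at an index of $\Delta$.

Once $A$ and $Y$ are given as colours, the map $\delta$ is FO-definable. Let $G_1$ be the graph joining each $y$ to the entries of the tuple in $\delta(y)$. Over all choices of the structure, of $A$ and of $Y$, the ordered graphs $(X,<,G_1)$ form a transduction of our class. They have bounded twin-width by Theorem~\ref{thm:binary}. By Theorem~\ref{thm:nbhd}, the tuples in $\Delta$ have $O(|A|)$ distinct sets of entries. Each set accounts for at most $(p+1)p^{p}$ indices, hence $|\Delta|=O(|A|)$.

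Choose $Y'\subseteq Y$ which $\delta$ maps bijectively onto $\Delta$, and add it as a third colour. Let $G_2$ join $y\in Y\setminus Y'$ to $y'\in Y'$ whenever the word of $y$ has a $1$ at index $\delta(y')$. These graphs have bounded twin-width for the same reason. The elements of $Y\setminus Y'$ have distinct neighbourhoods in $Y'$. So Theorem~\ref{thm:nbhd} gives $|Y|=O(|Y'|)=O(|A|)$.
\end{proof}

\subsection{Twins}

Two elements are \emph{$s$-twins} if they have the same type over $X\setminus Z$ for some set $Z$ of at most $s$ elements. We find twins by sampling, as in the packing lemmas for set systems~\cite{Haussler}.

\begin{lemma}\label{lem:twins}
For any monadically dependent class of structures $(X,<,T)$, there are $b$ and $s$ such that each of them with $n\ge b$ elements contains at least $n/4$ disjoint pairs of $s$-twins.
\end{lemma}

\begin{proof}
Take $c$ from Lemma~\ref{lem:types}. Set $b=4c+6$, choose $t$ with $(1-b^{-p})^t\le b^{-2}$, and set $s=pt$. Consider a maximal family of disjoint pairs of $s$-twins, and let $Y$ be the set of elements it does not cover. We show that $|Y|\le n/2$.

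Let $A\subseteq[n]$ contain all multiples of $b$, and each other element independently with probability $1/b$. Its expected size is at most $2n/b$. Two distinct elements $x,x'$ of $Y$ are not $s$-twins. We can thus greedily find $t$ tuples $\bar z$ with pairwise disjoint sets of entries, each satisfying $T_i(x;\bar z)\ne T_i(x';\bar z)$ for some $i$. These tuples fall in $A$ independently, each with probability at least $b^{-p}$. So $x$ and $x'$ have the same type over $A$ with probability at most $b^{-2}$.

Because of $T_0$, two elements outside $A$ with the same type are not separated by a multiple of $b$. This leaves at most $nb$ candidate pairs, so the expected number of pairs in $Y\setminus A$ with the same type is at most $n/b$. The size of $Y\setminus A$ is at most the number of such pairs plus the number of types. Taking expectations,
\[ |Y|\le \frac{2n}{b}+\frac nb+c\cdot\frac{2n}b=\frac n2. \qedhere \]
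\end{proof}

\subsection{Induction on the arity}

\begin{theorem}\label{thm:count}
Every monadically dependent class of ordered structures is exponential.
\end{theorem}

\begin{proof}
We proceed by induction on the largest arity $p$. The case $p\le2$ is Theorem~\ref{thm:binary}, so let $p\ge3$. By superposition, we can treat each relation separately. Thus let $\Cc$ be a monadically dependent class of structures $(X,<,T)$ with $T$ of arity $p$. We may assume that $\Cc$ is hereditary. Take $b,s$ from Lemma~\ref{lem:twins}.

Consider $S\in\Cc$ with $n\ge b$ elements. There is a set $X'$ of $\lceil n/4\rceil$ elements, each of which has an $s$-twin outside $X'$. For $x\in X'$, let $(\tau(x),g_1(x),\dots,g_s(x))$ be the lexicographically first tuple such that $\tau(x)\notin X'$, and $x,\tau(x)$ have the same type over $X\setminus\{g_1(x),\dots,g_s(x)\}$. Define a structure $S^*$ on $X$ with the following relations:
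\begin{itemize}
\item the order, the set $X'$, and the graphs of the functions $\tau,g_1,\dots,g_s$;
\item for all distinct $i,j\in[p]$ and $a\in[s]$, the set of tuples $(x_l)_{l\ne j}$ such that $x_i\in X'$, and $T(\bar x)$ holds when $x_j=g_a(x_i)$.
\end{itemize}
All of them are FO-definable from $S$ and the colour $X'$, and have arity at most $p-1$. The structures $S^*$ thus form a monadically dependent class of smaller arity. By induction, at most $C^n$ of them have size $n$, for some constant $C$.

\begin{claim}
The relation $T$ is determined by $S^*$ and by the restriction of $T$ to $X\setminus X'$.
\end{claim}
\begin{proof}
We recover $T(\bar x)$ by induction on the number of positions $i$ with $x_i\in X'$. If there is none, the value is given. Otherwise fix such an $i$. If $x_j=g_a(x_i)$ for some $j\ne i$ and some $a$, the value is recorded in $S^*$. If not, replacing the entry at position $i$ by $\tau(x_i)$ preserves the value, and decreases the number of positions in $X'$.
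\end{proof}

Hence $|\Cc_n|\le C^n\,|\Cc_{\lfloor 3n/4\rfloor}|$ for $n\ge b$, which gives $|\Cc_n|=O(C^{4n})$.
\end{proof}

Theorem~\ref{thm:gap} follows from Theorems~\ref{thm:BL} and~\ref{thm:count}.

\section{Hessians and partitions}\label{sec:hess}

Call $(X,<,T)$ \emph{$k$-grid free} if no Hessian of $T$ has a rank-$k$ grid. Throughout this section we fix such a structure, with $|X|=n$ and $T$ of arity $p\ge2$. All constants depend only on $p$ and $k$.

We view $T$ as a multilinear form on $p$ vectors of $\Ff^X$:
\[ T(v_1,\dots,v_p)=\sum_{\bar x\in T}v_1(x_1)\cdots v_p(x_p). \]
Fixing the vectors $\bar v=(v_l)_{l\ne i,j}$ leaves a bilinear form, whose matrix $H_{ij}(\bar v)$ is a Hessian, and all Hessians arise in this way. For $U,W\subseteq X$, let $\rho(U,W)$ be the largest rank of a submatrix $H[U,W]$ of a Hessian $H$. The function $\rho$ is symmetric, because the transpose of a Hessian is a Hessian. In each argument, it is monotone under inclusion and subadditive under union.

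Set $r=2^pk$. Two intervals $I,J$ of $X$ are \emph{linked} if $\rho(I,J)\ge r$. Enlarging linked intervals keeps them linked, and a singleton is linked to nothing.

\subsection{Grids of segments}

We need a version of the Marcus--Tardos theorem in which points are replaced by segments. A \emph{segment} of an $m\times m$ array is a non-empty set of consecutive positions in one row. A \emph{$K$-grid} of a family of segments consists of $K$ disjoint intervals of rows and $K$ disjoint intervals of columns, such that each of the $K^2$ cells entirely contains a segment of the family. The proof adapts the block recursion of~\cite{MT}.

\begin{lemma}\label{lem:segments}
For every $K$ there is an integer $C_K$ such that any family of pairwise disjoint segments of an $m\times m$ array with no $K$-grid has at most $C_Km$ members.
\end{lemma}

\begin{proof}
Let $f(m)$ be the largest size of such a family, and let $b=2K(K+1)$. By padding, it suffices to bound $f(m)$ when $m$ is a power of $b$. Let $\Fc$ be such a family, with $m\ge b$. Group the rows into \emph{bands} of $b$ consecutive rows, and the columns into \emph{blocks} of $b$ consecutive columns.

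Fix a band. From left to right, repeatedly cut off a shortest interval of columns that contains segments from at least $K$ rows of the band. If $K$ of these intervals contained segments from the same $K$ rows, we would have a $K$-grid. So there are at most $K2^b$ intervals. Delete the segments of the band which meet the last column of one of them. There are at most $bK2^b$ such segments. Removing these last columns cuts the band into stretches, each containing segments from fewer than $K$ rows. In each stretch, keep only the segments of a row which has the most. After doing so in all bands, we have a family $\Fc_1$ with
\[ |\Fc|\le K|\Fc_1|+K2^bm, \]
in which the segments of a same band use disjoint sets of columns.

Now fix a block. Call a band \emph{wide} if its intersection with the block contains $K$ segments of $\Fc_1$. There are at most $4^b$ choices for the column intervals of $K$ such segments, and $K$ bands with the same choice would give a $K$-grid. So at most $K4^b$ bands are wide. Delete the at most $bK4^b$ segments which lie in the block and in a wide band, and do so for all blocks.

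At this point, at most $K+1$ segments of a band meet any given block: at most $K-1$ inside it, and two crossing its borders. In each band, keep every $(K+1)$-th segment from left to right, starting with the first. The resulting family $\Fc_2$ satisfies
\[ |\Fc_1|\le (K+1)|\Fc_2|+K4^bm, \]
and two of its segments in a same band never meet a same block. Contracting bands and blocks therefore turns $\Fc_2$ into disjoint segments of an $(m/b)\times(m/b)$ array. A $K$-grid of these would lift to a $K$-grid of $\Fc$. We conclude that
\[ f(m)\le \tfrac b2\,f(m/b)+2K^24^bm, \]
and $f(m)\le4K^24^bm$ follows by induction from $f(1)\le1$.
\end{proof}

Different pairs of intervals may be linked by different Hessians. However, a random Hessian detects a constant fraction of the links.

\begin{lemma}\label{lem:nogrid}
There is a constant $K$ for which one cannot find disjoint intervals $I_1,\dots,I_K$ and disjoint intervals $J_1,\dots,J_K$ such that every $I_a$ is linked to every $J_b$.
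\end{lemma}

\begin{proof}
Suppose that $H_{ij}(\bar w)[I,J]$ has rank at least $r$, and let $\bar v$ be uniformly random. Write each $w_l$ as $v_l+(v_l+w_l)$ and expand by multilinearity. This expresses $H_{ij}(\bar w)$ as a sum of $2^{p-2}$ matrices, each distributed as $H_{ij}(\bar v)$. One of them always has rank at least $k$ on $I\times J$. By the union bound, $H_{ij}(\bar v)$ has rank at least $k$ on $I\times J$ with probability at least $2^{-p}$. If $i,j$ are also chosen at random, the probability is at least $\eta=2^{-p}p^{-2}$.

Let $K>C_k/\eta$. If intervals as in the statement existed, some Hessian would have rank at least $k$ on at least $\eta K^2>C_kK$ of the cells $I_a\times J_b$. Lemma~\ref{lem:segments}, applied to these cells as segments of length one in a $K\times K$ array, would give a rank-$k$ grid in this Hessian.
\end{proof}

\subsection{Merging intervals}

If $\Pc$ is a partition of $X$ into intervals, a \emph{$\Pc$-interval} is a union of consecutive parts. We merge parts greedily as in~\cite{GM}, and in rounds as in~\cite{TW2}.

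\begin{lemma}\label{lem:sequence}
There are a constant $D$ and a partition sequence $\Pc_n,\dots,\Pc_1$ of $X$, whose parts are intervals, such that no part of any $\Pc_m$ is linked to more than $D$ pairwise disjoint $\Pc_m$-intervals. Furthermore, the sequence can be described with $O(n)$ bits.
\end{lemma}

\begin{proof}
Let $D=6C_K$, with $K$ from Lemma~\ref{lem:nogrid}. The partition into singletons has the required property. Suppose that we have reached $\Pc_m$ with $m\ge2$. Form $\lfloor m/2\rfloor\ge m/3$ disjoint pairs of consecutive parts, starting from the left. For the union $I$ of each pair, choose a largest family of disjoint $\Pc_m$-intervals linked to $I$.

These families are disjoint segments in an array whose rows are the pairs and whose columns are the parts. By Lemma~\ref{lem:nogrid} they have no $K$-grid, so by Lemma~\ref{lem:segments} there are at most $C_Km$ segments. Hence at least $m/6$ pairs have at most $D$ segments. Merge these pairs one at a time, from left to right. The property is maintained, as an interval of a coarser partition is also a $\Pc_m$-interval.

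This round is described by at most $m$ bits, and leaves at most $5m/6$ parts. All rounds together thus take at most $6n$ bits.
\end{proof}

We fix this sequence. Two parts of $\Pc_m$ are \emph{adjacent} if they are equal or linked. Each part is adjacent to at most $D+1$ parts. For $I\in\Pc_m$, let $W_m(I)$ be the union of the parts not adjacent to $I$. Two elements which lie in adjacent parts still do so after further merges. Therefore
\begin{equation}\label{eq:mono}
W_{m-1}(J)\subseteq W_m(I)\qquad\text{whenever } I\in\Pc_m,\ J\in\Pc_{m-1},\ I\subseteq J.
\end{equation}

\begin{lemma}\label{lem:far}
Every $I\in\Pc_m$ satisfies $\rho(I,W_m(I))\le(2D+1)r$.
\end{lemma}

\begin{proof}
From left to right, repeatedly cut off a shortest $\Pc_m$-interval linked to $I$. This happens at most $D$ times. Removing the last part of each of these intervals leaves at most $D+1$ intervals of $X$, none of which is linked to $I$. Together with the removed parts that are not linked to $I$, they cover $W_m(I)$. We conclude by subadditivity.
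\end{proof}

\subsection{From ranks to types}

We now turn bounds on Hessians into bounds on $T$ itself.

\begin{lemma}\label{lem:multilinear}
Let $F$ be a multilinear map between finite vector spaces over $\Ff$, with at most $p$ arguments. Suppose that fixing all arguments but one always gives a linear map of rank at most $R$. Then $F$ takes at most $2^{pR}$ values.
\end{lemma}

\begin{proof}
Start from any input, and replace its arguments one after the other by independent uniform vectors. Whatever happened before, each replacement preserves the value with probability at least $2^{-R}$. The final input is uniform. So each value of $F$ is taken by at least a $2^{-pR}$ fraction of the inputs.
\end{proof}

\begin{lemma}\label{lem:states}
There is a constant $q$ with the following property. Let $P\subseteq[p]$ be non-empty, let $I_i\in\Pc_m$ for $i\in P$, and let $W=\bigcap_{i\in P}W_m(I_i)$. Then the tuples $\bar x\in\prod_{i\in P}I_i$ define at most $q$ distinct functions
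\[ \bar z\longmapsto T(\bar x,\bar z),\qquad \bar z\in W^{[p]\setminus P}. \]
\end{lemma}

\begin{proof}
If $P=[p]$ there are at most two functions, so assume otherwise. Let $U=\bigcup_{i\in P}I_i$. By Lemma~\ref{lem:far}, we have $\rho(U,W)\le R$ for $R=p(2D+1)r$. Restrict the multilinear form $T$ to vectors of $\Ff^U$ at the positions in $P$, and of $\Ff^W$ at the other positions.

Fix $i\in P$ and the vectors at the positions in $P\setminus\{i\}$. Map $(v_j)_{j\notin P}$ to the resulting linear form in $v_i$. When only $v_j$ varies, this map is given by the submatrix on $U\times W$ of a Hessian, so it has rank at most $R$. By Lemma~\ref{lem:multilinear}, we obtain at most $R'=2^{pR}$ linear forms in $v_i$.

Now let $F$ map $(v_i)_{i\in P}$ to the resulting multilinear form in $(v_j)_{j\notin P}$. When only $v_i$ varies, the kernel of $F$ is the common kernel of the linear forms just counted, so the rank is at most $R'$. By Lemma~\ref{lem:multilinear} again, $F$ takes at most $q=2^{pR'}$ values. The functions of the statement are the values of $F$ on unit vectors.
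\end{proof}

\subsection{Counting grid free structures}

A first consequence is that $T$ can be evaluated along the partition sequence with a bounded table per merge, in the manner of the local types of~\cite{TW1,GPPT}.

\begin{lemma}\label{lem:gridcount}
For fixed $p$ and $k$, there are $2^{O(n)}$ structures $(X,<,T)$ of size $n$ which are $k$-grid free.
\end{lemma}

\begin{proof}
We describe $T$ with $O(n)$ bits, starting with the sequence of Lemma~\ref{lem:sequence}. Suppose that $\Pc_{m-1}$ is obtained by merging $I',I''$ into $I$. Any other part adjacent to $I'$ or $I''$ is adjacent to $I$, and adjacency between other parts does not change. So $O(1)$ bits suffice to recover adjacency in $\Pc_m$ from adjacency in $\Pc_{m-1}$. We record them for all $m$.

Let $\bar x\in X^P$, with $P\subseteq[p]$ non-empty. Its \emph{$m$-location} is the tuple of parts of $\Pc_m$ containing its entries. Join two positions when their parts are adjacent. The connected components of this graph split $\bar x$ into its \emph{$m$-components}. If there is only one, the tuple and its location are \emph{$m$-connected}, and the \emph{$m$-state} of $\bar x$ is the function it defines in Lemma~\ref{lem:states}. In each connected location, we number the states with elements of $[q]$.

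\begin{claim}
The $(m-1)$-state of an $(m-1)$-connected tuple is determined by its $m$-location and the $m$-states of its $m$-components.
\end{claim}
\begin{proof}
Let $\bar x,\bar y$ agree on these data, and let $\bar z$ be in the domain of their $(m-1)$-states. Turn $(\bar x,\bar z)$ into $(\bar y,\bar z)$ by replacing one $m$-component at a time. At each replacement, all other entries lie in parts of $\Pc_m$ which are not adjacent to the parts of that component. This holds by definition for the other components, and by~\eqref{eq:mono} for $\bar z$. Since the old and new components have the same $m$-state, the value of $T$ does not change.
\end{proof}

If a connected $(m-1)$-location has no part adjacent to the new part $I$, then it is also a connected $m$-location, with the same set $W$ and the same states. For these locations we keep the same numbering. Since adjacency has bounded degree, there are $O(1)$ other connected $(m-1)$-locations. For each of them we record the table given by the claim, using $O(1)$ bits.

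An $n$-location contains a single tuple, whose state we number $1$. From there, the tables give the number of the $m$-state of every $m$-connected tuple, for $m=n,\dots,1$. Finally, every $\bar x\in X^p$ is $1$-connected, and its $1$-state is the value $T(\bar x)$. We record which number stands for which value.
\end{proof}

\section{Reducing the arity}\label{sec:arity}

For a binary relation $E$, write $E(u)=\{x : (u,x)\in E\}$. The next lemma trades two variables of $T$ for one.

\begin{lemma}\label{lem:reduce}
For all $p\ge2$ and $k$, there are $L$ and $d$ such that every $k$-grid free structure $(X,<,T)$ with $T$ of arity $p$ admits binary relations $E_0,\dots,E_L$ on $X$ satisfying the following.
\begin{enumerate}
\item The structure $(X,<,E_0,\dots,E_L)$ has twin-width at most $d$.
\item For every $\bar x\in X^p$, there are positions $i<j$, indices $a,b$, and $u\in X$ such that $x_i\in E_a(u)$ and $x_j\in E_b(u)$, and $T(\bar x)$ does not change when $x_i$ and $x_j$ are replaced by arbitrary elements of $E_a(u)$ and $E_b(u)$ respectively.
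\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=[n]$, and consider the sequence $\Pc_n,\dots,\Pc_1$ of Section~\ref{sec:hess}. Let $\Qc_m$ be obtained by splitting each $I\in\Pc_m$ according to types over $W_m(I)$. The order plays no role in these types, since $I$ is an interval disjoint from $W_m(I)$. By Lemma~\ref{lem:states} applied to each single position, $I$ is split into at most $h=q^p$ parts. By~\eqref{eq:mono}, $\Qc_m$ refines $\Qc_{m-1}$.

Suppose that $\Pc_{m-1}$ is obtained by merging $I'<I''$ into $I$. We name this merge by $u=\max I'$, so that each $u<n$ names exactly one merge. At most $L=(D+2)h$ parts of $\Qc_m$ lie in parts of $\Pc_{m-1}$ adjacent to $I$. List them as $E_1(u),\dots,E_L(u)$, padding with empty sets. Let $E_1(n),\dots,E_L(n)$ be empty, and let $E_0$ be equality.

\begin{claim}
The second property holds.
\end{claim}
\begin{proof}
If $x_i=x_j$ for some $i<j$, take $a=b=0$ and $u=x_i$. Otherwise, the entries of $\bar x$ lie in pairwise non-adjacent parts of $\Pc_n$. Let $m\ge2$ be the smallest index for which they lie in pairwise non-adjacent parts of $\Pc_m$. Let $u$ name the next merge, which creates $I\in\Pc_{m-1}$.

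Two entries $x_i,x_j$ lie in adjacent parts of $\Pc_{m-1}$. One of these parts is $I$, since nothing else has changed, so both are adjacent to $I$. The parts of $\Qc_m$ containing $x_i$ and $x_j$ are therefore some $E_a(u)$ and $E_b(u)$. Let $J\in\Pc_m$ contain $x_i$. All other entries are in $W_m(J)$, so replacing $x_i$ by an element of $E_a(u)$ preserves the value of $T$. This does not change the parts of $\Pc_m$ containing the entries, and the same argument then applies to $x_j$.
\end{proof}

To bound the twin-width, let $\Rc_m$ be obtained from $\Qc_m$ by isolating the maximum of each part of $\Pc_m$ as a singleton. Then $\Rc_n$ is the partition into singletons, $\Rc_m$ refines $\Rc_{m-1}$, and each part of $\Pc_m$ contains at most $h+1$ parts of $\Rc_m$.

\begin{claim}
If $Q,Q'\in\Rc_m$ lie in non-adjacent parts $J,J'$ of $\Pc_m$, then they are homogeneous.
\end{claim}
\begin{proof}
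This is clear for $<$ and $E_0$. By symmetry, it suffices to show that $E_a$ is constant on $Q\times Q'$ for $a\ge1$.

If $Q=\{u\}$ with $u=\max J$, then the merge named by $u$, if any, has not yet taken place in $\Pc_m$. So $E_a(u)$ is empty or is a part of some $\Qc_{m'}$ with $m'\le m$. Hence it contains $Q'$ or is disjoint from it.

Otherwise, each $u\in Q$ names a merge that has already taken place. Just after that merge, $E_a(u)$ was contained in a part adjacent to the part of $u$. This remains true in $\Pc_m$, so $E_a(u)$ is disjoint from $J'$.
\end{proof}

Pass from $\Rc_m$ to $\Rc_{m-1}$ by merging two parts at a time. In each intermediate partition, a part of $\Pc_{m-1}$ contains at most $2(h+1)$ parts. Moreover, parts lying in non-adjacent parts of $\Pc_{m-1}$ are homogeneous, by the claim for $\Rc_{m-1}$. Finish by merging the at most $h+1$ parts of $\Rc_1$. This partition sequence has width at most $d=2(D+1)(h+1)$.
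\end{proof}

\begin{theorem}\label{thm:factor}
Let $\Cc$ be an exponential class of structures $(X,<,T)$, with $T$ of arity $p\ge2$. There are a class $\Dc$ of ordered binary structures of bounded twin-width and a formula $\psi$, which is a disjunction of tree products, such that for every $(X,<,T)\in\Cc$, the relation $T$ is defined by $\psi$ in some structure of $\Dc$ on the same ordered set.
\end{theorem}

\begin{proof}
We proceed by induction on $p$. For $p=2$, take $\Dc=\Cc$ and the tree with one edge, using Theorem~\ref{thm:binary}. Let $p\ge3$. By Corollary~\ref{cor:easy} and Theorem~\ref{thm:binary}, the structures of $\Cc$ are $k$-grid free for some $k$. Apply Lemma~\ref{lem:reduce} to each of them. For $i<j$ and $0\le a,b\le L$, write $\bar z=(x_l)_{l\ne i,j}$, and define a relation of arity $p-1$ by
\[ T_{ijab}(u,\bar z)\iff \forall x_i\in E_a(u)\ \ \forall x_j\in E_b(u)\quad T(\bar x). \]
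Then
\begin{equation}\label{eq:step}
T(\bar x)\iff\bigvee_{i,j,a,b}\ \exists u\quad E_a(u,x_i)\wedge E_b(u,x_j)\wedge T_{ijab}(u,\bar z).
\end{equation}
Indeed, the implication from right to left holds by definition, and the other is the second property of Lemma~\ref{lem:reduce}.

The structures $(X,<,E_0,\dots,E_L)$ have bounded twin-width, so they form an exponential class. By Lemma~\ref{lem:closure}, its superposition with $\Cc$ is exponential, and so is the class of structures $(X,<,T_{ijab})$ for each choice of indices. By induction, $T_{ijab}$ is given by a fixed disjunction of tree products. Substitute it in~\eqref{eq:step} and distribute. In each tree, the leaf $u$ becomes a node of degree three, with the two new leaves $x_i$ and $x_j$. We thus obtain a fixed disjunction of tree products for $T$.

The binary relations involved come from boundedly many exponential classes on the same order. Their superposition $\Dc$ is exponential, hence has bounded twin-width.
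\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Corollary~\ref{cor:easy} shows that~\ref{it:exp} implies~\ref{it:dep} and~\ref{it:hess}. Theorem~\ref{thm:factor}, applied to each relation, shows that~\ref{it:exp} implies~\ref{it:fact}. Theorem~\ref{thm:count} shows that~\ref{it:dep} implies~\ref{it:exp}.

For the last two implications, we can by superposition treat each relation $T$ separately, and unary relations are harmless. Assume~\ref{it:hess}. By Theorem~\ref{thm:binary}, the structures $(X,<,T)$ are $k$-grid free for some $k$. So are their induced substructures, whose Hessians are submatrices of Hessians of $T$. Lemma~\ref{lem:gridcount} then gives~\ref{it:exp}. Assume~\ref{it:fact}. Then $T$ is defined by one of finitely many formulas in a superposition of boundedly many exponential classes, and Lemma~\ref{lem:closure} gives~\ref{it:exp}.
\end{proof}

\section{Algorithmic implementation}\label{sec:algo}

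The only step of the construction which is not plainly polynomial is to decide whether two intervals are linked, since there are exponentially many Hessians. For this we use small-bias sets. A multiset $B$ of vectors of $\Ff^n$ is \emph{$\varepsilon$-biased} if, for every non-zero linear form $\ell$, the average of $(-1)^{\ell(v)}$ over $B$ has absolute value at most $\varepsilon$. Naor and Naor~\cite{NN} construct one in time polynomial in $n/\varepsilon$.

\begin{lemma}\label{lem:algo}
In Theorem~\ref{thm:factor}, the structure of $\Dc$ can be computed from $(X,<,T)$ in time $O(n^{cp})$, where $c$ is an absolute constant and the hidden factor depends on $\Cc$.
\end{lemma}

\begin{proof}
Let $B$ be $\varepsilon$-biased for $\varepsilon=2^{-r^2}$. Consider an affine subspace of codimension $e\le r^2$. Expanding its indicator function into characters shows that it contains a fraction at least $2^{-e}(1-(2^e-1)\varepsilon)>0$ of $B$.

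Now take an $r\times r$ submatrix of a Hessian $H_{ij}(\bar v)$. Its $r^2$ entries are linear in each $v_l$. We can therefore replace the vectors $v_l$, one at a time, by vectors of $B$ without changing this submatrix. So all links are witnessed by the at most $p^2|B|^{p-2}$ Hessians whose vectors are in $B$. Computing their ranks on all pairs of intervals gives all links in time $n^{O(p)}$, up to a factor depending on $r$ and $p$.

The largest families of disjoint intervals in Lemma~\ref{lem:sequence} are found greedily. The partitions $\Qc_m$ and the relations $E_a$ and $T_{ijab}$ are then computed from their definitions in time $n^{O(p)}$. The recursion on the arity treats a bounded number of relations in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mc}]
The class is exponential by Theorem~\ref{thm:count}. Apply Lemma~\ref{lem:algo} to each relation of arity at least two, and superpose the results with the unary relations. This gives an ordered binary structure from a fixed exponential class. By Theorem~\ref{thm:binary}, we can compute a partition sequence of bounded width for it. None of this depends on $\phi$.

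Replace each relation in $\phi$ by its defining formula from Theorem~\ref{thm:factor}. The new sentence depends only on $\phi$ and $\Cc$. Given the partition sequence, the algorithm of~\cite{TW1} evaluates it on the binary structure in time $f(|\phi|)\cdot n$.
\end{proof}

\section{Transducing structures from separable permutations}\label{sec:sep}

We finally return to permutations, seen as sets with two linear orders. A permutation is \emph{separable} if it is built from the one-element permutation by direct and skew sums. We use two results of Bonnet, Bourneuf, Geniet and Thomass\'e.

\begin{theorem}[\cite{BBGT}]\label{thm:BBGT}
Every class of permutations avoiding a pattern is contained in $\Sep^\kappa$ for some $\kappa$. Moreover, there is one class of permutations avoiding a pattern of which every class of binary structures of bounded twin-width is a transduction.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
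Choose $\kappa$ such that $\Sep^\kappa$ contains the class given by the second statement of Theorem~\ref{thm:BBGT}.

Suppose that the structures of $\Cc$ can be ordered so as to form an exponential class. By Theorem~\ref{thm:factor} and superposition, $\Cc$ is a transduction of a class of binary structures of bounded twin-width. The latter is a transduction of $\Sep^\kappa$, hence so is $\Cc$.

Conversely, suppose that $\Cc$ is a transduction of $\Sep^\kappa$. The class $\Sep^\kappa$ is hereditary and has $2^{O(\kappa n)}$ members of size $n$, so it is monadically dependent by Corollary~\ref{cor:easy}. Modify the transduction so that it also outputs the first order of the permutation. This orders the structures of $\Cc$ into a monadically dependent class, which is exponential by Theorem~\ref{thm:count}.
\end{proof}

\end{document}
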